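\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Db}{\overline{D}}

\title{Out of reach of the Melnikov method: Arnold diffusion fails on a dense set, and generically is arbitrarily slow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Arnold diffusion in nearly integrable systems $h(p)+\varepsilon f(p,\theta)$ is not a robust property of the perturbation, and that no bound on the diffusion time holds generically. For every nondegenerate analytic $h$, in any dimension, Arnold's conjecture fails for a dense set of $f$ in the Banach space of functions analytic on a fixed complex domain. It fails for all small $\varepsilon$ at once: invariant hypersurfaces confine an open set of nearly full measure to small cells, forever. In three degrees of freedom we also construct hypersurfaces which confine every orbit. We deduce that, given any function $T$, a Baire generic analytic pair $(h,f)$ is stable for time $T(\varepsilon)$ along a sequence $\varepsilon\to0$. For smooth perturbations both phenomena occur for every steep $h$, in every dimension.
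\end{abstract}

\textbf{AMS classification numbers:} 37J40, 37J25, 70H08

\section{Introduction}

The Melnikov method \cite{M} is the classical way to prove that the invariant manifolds of a perturbed integrable system intersect transversally. Arnold \cite{A64} used chains of such intersections to build orbits whose actions drift by an amount which does not depend on the size $\varepsilon$ of the perturbation. When the unperturbed system already has a hyperbolic part (the \emph{a priori unstable} case), this approach has three valuable features \cite{DLS,Tr}. Diffusion follows from a computation of finite order in $\varepsilon$. It takes place for all small $\varepsilon$, for open sets of perturbations. Its time can be estimated. Capi\'nski and Zgliczy\'nski \cite{CZ} showed that the transversality can even be validated in interval arithmetic over an explicit range $0<\varepsilon\leq\varepsilon_0$, and the same was later done for diffusion itself \cite{CG}.

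Arnold's conjecture \cite{A94} concerns the \emph{a priori stable} case, in which the unperturbed Hamiltonian $h$ depends on the actions only. For convex $h$ and smooth perturbations, diffusion has been established in the cusp-residual sense of Mather \cite{Ma,BKZ,KZ,Mar,CX}. A recent preprint of Gulkanov \cite{G} gives a proof of the conjecture for an open and dense set of analytic $h$, a residual set of analytic perturbations, and all small $\varepsilon$. These are category arguments. They do not produce an open set of perturbations which diffuse for all small $\varepsilon$, and they do not bound the time. One may hope that this is a defect of the proofs, and that a sufficiently refined Melnikov theory would restore the three features. In particular, Nekhoroshev's theorem \cite{N} gives a lower bound for the time which is exponential in a power of $1/\varepsilon$. Such a time scale is attained in examples \cite{Be,Z}, and it has long been expected to be the typical one \cite{Ch}.

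We show that all three features are lost. We have three groups of results.

The first concerns openness. For any nondegenerate analytic $h$, we prove that Arnold's conjecture fails for a \emph{dense} set of analytic perturbations (Theorem \ref{th:dense}). The complex domain is fixed in advance, the perturbation does not depend on $\varepsilon$, and the failure occurs for every small $\varepsilon$. The obstruction consists of invariant hypersurfaces. They cut all of the phase space, except for a set whose measure tends to zero with $\varepsilon>0$, into small invariant cells.

The second concerns the order of perturbation theory and the time. We show that a finite expansion in $\varepsilon$, with arbitrary polynomial terms, can be completed to an analytic family in which \emph{every} orbit is stable for all time (Theorem \ref{th:stable}). This holds for convex $h$ in any dimension, and for a dense set of $h$ in three degrees of freedom. In the latter case the complex domain can again be prescribed. We deduce that for a generic analytic system with three degrees of freedom the diffusion time exceeds any function of $\varepsilon$ given in advance, along a sequence $\varepsilon\to0$ (Theorem \ref{th:time}). Thus a generic existence theorem such as that of \cite{G} cannot be supplemented by any time estimate.

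The third concerns smooth perturbations. There we can block any prescribed passage for all small $\varepsilon$, and we obtain the result on the time for every steep $h$ and every dimension (Theorem \ref{th:smooth}).

The constructions use several older ideas. Restoring an invariant torus by a correction of order $\varepsilon^2$ is the basis of Hamiltonian control theory \cite{VCCL}. Confining resonant motions by the energy and by the actions transverse to the resonance is the mechanism of Nekhoroshev's theory \cite{N,L}. What we add is a way of choosing the hypersurfaces so that the small divisors cancel on the whole complex domain, and a way of serving all values of $\varepsilon$ with a single perturbation.

Our results have the following limits. We do not know whether Theorem \ref{th:time} holds, on a fixed complex domain, in four or more degrees of freedom. Our perturbations depend on the actions, so nothing is claimed for the class of potentials. Genericity is always meant in the sense of Baire, and not of measure.

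The two subsections below give the setting and the main idea. Section \ref{sec:prel} collects elementary facts. The three groups of results are proved in sections \ref{sec:dense}, \ref{sec:walls} and \ref{sec:smooth}. Section \ref{sec:example} contains an explicit example. Two technical lemmas are proved in the appendix.

\subsection{The setup}

Let $D\subset\R^n$ be an open ball and let $\T^n=\R^n/(2\pi\Z)^n$. We consider the equations
\begin{equation*}
\theta'=\partial_pH,\qquad p'=-\partial_\theta H,\qquad H(p,\theta)=h(p)+\varepsilon f(p,\theta),
\end{equation*}
and write $\omega=\nabla h$. We fix arbitrary $\rho,\sigma>0$ and put
\begin{equation*}
\Omega=\{p\in\C^n:\mathrm{dist}(p,D)\leq\rho\},\qquad
\T^n_\sigma=\{\theta\in\C^n/(2\pi\Z)^n:|\mathrm{Im}\,\theta_i|\leq\sigma\}.
\end{equation*}
Let $\A$ be the Banach space of functions which are continuous on $\Omega\times\T^n_\sigma$, holomorphic in the interior and real at real points, with the supremum norm. Let $\A_0\subset\A$ consist of the functions which do not depend on $\theta$.

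Arnold's conjecture says that for $n\geq3$ a generic pair $(h,f)$ has the following property.
\begin{itemize}
\item[(A)] If $p_1,p_2$ lie in one connected component of a level set of $h$ in $D$, and $V_1,V_2$ are their neighborhoods, then for all sufficiently small $\varepsilon\neq0$ some solution passes from $V_1\times\T^n$ to $V_2\times\T^n$.
\end{itemize}

\begin{definition}
For $\delta>0$, the drift time $\tau(H,\delta)\in(0,\infty]$ is the infimum of all $t>0$ for which $H$ has a solution with $p([0,t])\subset\Db$ and $|p(t)-p(0)|\geq\delta$.

Let $T:(0,1)\to(0,\infty)$ be a function. A pair $(h,f)$ is $T$-slow if there is a sequence of positive numbers $\varepsilon_j\to0$ such that
\begin{equation*}
\tau(h+\varepsilon_jf,1/j)>T(\varepsilon_j)\qquad\text{for all }j\geq1.
\end{equation*}
\end{definition}

Thus $\tau(H,\delta)=\infty$ means that no solution ever drifts by $\delta$ within $\Db$.

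\subsection{The main idea}

A torus $p=P+\partial_\theta W(P,\theta)$ is invariant when the Hamiltonian is constant on it. In KAM theory one solves this equation for $W$. We solve it for the perturbation instead, and we allow different tori to be invariant for different values $\varepsilon=e(P)$ of the parameter:
\begin{equation}
h(P+\partial_\theta W)+e(P)\,\tilde f(P+\partial_\theta W,\theta)=\text{a function of }P. \label{eq:idea}
\end{equation}
Since the tori foliate the phase space, (\ref{eq:idea}) defines a single function $\tilde f$. For each $\varepsilon$, the tori with $e(P)=\varepsilon$ form an invariant hypersurface of $h+\varepsilon\tilde f$.

Let $f$ be a trigonometric polynomial, let $S$ solve its first order averaging equation, and take $W=eS$. Then $\tilde f-f$ has the size of $e\,|\partial_\theta S|^2$. The function $S$ has poles on finitely many resonances. If $e$ is small and has double zeros there, then the poles cancel, and $\tilde f$ is close to $f$ on the whole complex domain.

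These hypersurfaces do not stop the motion along the resonances. To cut a resonance we use a hypersurface defined by the energy and by the actions which this resonance conserves. It must avoid all the other resonances, also in the complex domain. In three degrees of freedom we achieve this by taking a nonzero level set of a resultant which vanishes on them.

\section{Preliminaries\label{sec:prel}}

\subsection{Notations and conventions}

For $k\in\Z^n$ we put $|k|=\sum|k_i|$. A finite sum $\sum f_k(p)\exp(ik\cdot\theta)$ has \emph{degree} at most $N$ if $f_k=0$ for $|k|>N$. We call it a \emph{polynomial perturbation} if it is real and the $f_k$ are polynomials. Such functions are dense in $\A$. (Use Fej\'er means in $\theta$, then a dilation and polynomial approximation on the compact convex set $\Omega$.) They are also dense in $C^r(\Db\times\T^n)$ for $r\leq\infty$.

A holomorphic function is called real if it is real at real points. A continuum is a compact connected set with more than one point. The derivative of $u$ along the flow of $H$ is denoted by $\{u,H\}$, so that $\{h,S\}=-\omega\cdot\partial_\theta S$.

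\subsection{Invariant sets and drift times}

We use two standard facts.
\begin{itemize}
\item[(I1)] If $H$ is constant on the graph of a closed one-form on $\T^n$, then this graph is invariant.
\item[(I2)] If $\{u,H\}=uw$ with $w$ continuous, then the sign of $u$ is constant along every solution.
\end{itemize}
The next lemma converts exact stability on a dense set into a generic statement.

\begin{lemma}
\label{lem:baire} Let $\mathcal X$ be a complete metric space of pairs $(h,f)$, in which convergence implies $C^1$ convergence on $\Db\times\T^n$. Assume that for every $\delta>0$ the pairs which satisfy $\tau(h+\varepsilon f,\delta)=\infty$ for some $\varepsilon\in(0,\delta)$ are dense. Then, for every $T$, the $T$-slow pairs form a residual subset of $\mathcal X$.
\end{lemma}

\begin{proof}
Let $H_\nu\to H$ in $C^1$ and $\tau(H_\nu,\delta)\leq t<\infty$. By the Arzel\`a--Ascoli theorem, the drifting solutions of $H_\nu$ accumulate on a drifting solution of $H$, so $\tau(H,\delta)\leq t$. Hence the set
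\begin{equation*}
\mathcal O_j=\bigcup_{0<\varepsilon<1/j}\{(h,f):\tau(h+\varepsilon f,1/j)>T(\varepsilon)\}
\end{equation*}
is open. It is dense by assumption. Every pair in $\bigcap_j\mathcal O_j$ is $T$-slow.
\end{proof}

\section{Invariant hypersurfaces for all small parameters\label{sec:dense}}

In this section $h$ is real and holomorphic in a neighborhood of $\Omega$. We assume only the following nondegeneracy condition:
\begin{equation}
k\cdot\omega\not\equiv0\qquad\text{for all }k\in\Z^n\setminus\{0\}. \label{eq:nondeg}
\end{equation}

\begin{theorem}
\label{th:dense} Let $f\in\A$ and $\delta>0$. There exist $\tilde f\in\A$ with $\Vert\tilde f-f\Vert<\delta$, constants $C,\varepsilon_0>0$, and a real analytic function $\Pi\not\equiv0$ on $\Db$, with the following properties.
\begin{enumerate}
\item The connected components of $\{p\in D:\Pi(p)\neq0\}$, which we call cells, have diameters smaller than $\delta$.
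\item For every $\varepsilon\in(0,\varepsilon_0)$, each solution of $h+\varepsilon\tilde f$ with $p(0)\in D$ and
\begin{equation*}
|\Pi(p(0))|>C\sqrt\varepsilon
\end{equation*}
exists for all $t\in\R$, and $p(t)$ never leaves the cell of $p(0)$.
\item There is an open set $U\subset D$, whose complement in $D$ has measure smaller than $\delta$, such that the same conclusion holds for all $p(0)\in U$ and all $\varepsilon\in(-\varepsilon_0,\varepsilon_0)$.
\end{enumerate}
In particular, for $n\geq3$, the perturbations for which (A) fails are dense in $\A$.
\end{theorem}

\begin{proof}
By density we may assume that $f$ is a polynomial perturbation,
\begin{equation*}
f=f_0(p)+\sum_{k\in\K}f_k(p)\exp(ik\cdot\theta),
\end{equation*}
with a finite set $\K=-\K\subset\Z^n\setminus\{0\}$. Let $q\not\equiv0$ be a real polynomial which vanishes on $\partial D$ and on a grid of hyperplanes that cuts $D$ into pieces of diameter smaller than $\delta$. We put
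\begin{equation*}
\Pi=q\prod_{k\in\K}k\cdot\omega,\qquad
\hat S(P,\theta)=\sum_{k\in\K}\frac{i\,\Pi(P)}{k\cdot\omega(P)}\,f_k(P)\exp(ik\cdot\theta).
\end{equation*}
By (\ref{eq:nondeg}) we have $\Pi\not\equiv0$, and the first claim holds. Each denominator is a factor of $\Pi$, so $\hat S$ is holomorphic near $\Omega\times\T^n_\sigma$. It is real and satisfies
\begin{equation}
\omega\cdot\partial_\theta\hat S=-\Pi\,(f-f_0). \label{eq:homol}
\end{equation}
We fix $c>0$ so small that the complement in $D$ of $U=\{p\in D:\Pi(p)^2>8c\}$ has measure smaller than $\delta$. For a small $\eta>0$ we define
\begin{equation*}
g(P)=\eta\left(c-\Pi(P)^2\right),\qquad e=g\,\Pi^2,\qquad W=g\,\Pi\,\hat S.
\end{equation*}

We first construct $\tilde f$. Since $W=O(\eta)$ in a fixed neighborhood of $\Omega\times\T^n_\sigma$, the contraction principle shows that for small $\eta$ the equation
\begin{equation}
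p=P+\partial_\theta W(P,\theta) \label{eq:tori}
\end{equation}
has a unique solution $P=P(p,\theta)$ close to $p$. It is real and holomorphic near $\Omega\times\T^n_\sigma$, and $P-p=O(\eta)$. With this $P$ we set
\begin{equation*}
\tilde f(p,\theta)=f(P,\theta)-g(P)\,Q(P,\theta),
\end{equation*}
where
\begin{equation*}
Q(P,\theta)=\int_0^1(1-s)\,D^2h(P+s\,\partial_\theta W)\left(\partial_\theta\hat S,\partial_\theta\hat S\right)ds.
\end{equation*}
Then $\tilde f\in\A$ and $\Vert\tilde f-f\Vert=O(\eta)$. By Taylor's formula and (\ref{eq:homol}),
\begin{align*}
h(p)&=h(P)+g\,\Pi\;\omega\cdot\partial_\theta\hat S+g^2\Pi^2Q\\
&=h(P)-e\,(f-f_0)+e\,g\,Q,
\end{align*}
where the right hand side is evaluated at $(P,\theta)$. Therefore
\begin{equation}
h(p)+e(P)\,\tilde f(p,\theta)=h(P)+e(P)\,f_0(P). \label{eq:HJ}
\end{equation}
For a fixed real $P$, equation (\ref{eq:tori}) defines the graph of a closed one-form. By (\ref{eq:HJ}) and (I1), this torus is invariant for $h+e(P)\tilde f$.

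We now fix $\varepsilon$, and let $s>0$ be a root of
\begin{equation}
\eta\,s\,(c-s)=\varepsilon. \label{eq:root}
\end{equation}
On the set $\{(p,\theta):\Pi(P(p,\theta))^2=s\}$ we have $e(P)=\varepsilon$. This set is thus a union of invariant tori of $h+\varepsilon\tilde f$, and no solution can cross it. The function $W$ contains the factor $\eta\,\Pi$, so $|p-P|\leq\mathrm{const}\cdot\eta\,|\Pi(P)|$. For small $\eta$ this gives
\begin{equation*}
\tfrac12|\Pi(P)|\leq|\Pi(p)|\leq2|\Pi(P)|\qquad\text{on }\Db\times\T^n.
\end{equation*}
Consider a solution with $p(0)\in D$ and $\Pi(p(0))^2>4s$. It starts with $\Pi(P)^2>s$, and this inequality persists. Hence $\Pi(p(t))^2>s/4$ as long as $p(t)\in\Db$. Since $\Pi$ vanishes on $\partial D$, the point $p(t)$ stays in a compact subset of its cell, and the solution exists for all $t$.

Let $\varepsilon_0=\eta c^2/4$. For $0<\varepsilon<\varepsilon_0$, equation (\ref{eq:root}) has a root $s\in(0,c/2)$, and this root satisfies $s\leq2\varepsilon/(\eta c)$. This proves the second claim, with $C^2=8/(\eta c)$. For $|\varepsilon|<\varepsilon_0$ there is a root $s\in(c/2,2c)$, which proves the third claim.

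Finally, take a small ball around a regular point of $h$ in $D$. If $\delta$ is small, then for every $p_1$ in this ball the component of the level set through $p_1$ contains a point $p_2$ with $|p_2-p_1|>2\delta$. Choosing $p_1$ with $\Pi(p_1)\neq0$, we see from the first two claims that (A) fails for $(h,\tilde f)$.
\end{proof}

\begin{remark}
The function $\tilde f$ depends analytically on the coefficients of $f$, and $\eta$ can be chosen uniformly when these range over a bounded set. So a compact finite parameter family of polynomial perturbations of bounded degrees can be approximated by a family all of whose members violate (A).
\end{remark}

\begin{remark}
There is no conflict with the Poincar\'e--Fermi theorem on the nonexistence of invariant hypersurfaces \cite{F,BFGG}. That theorem needs infinitely many nonzero Fourier coefficients on the limit of the hypersurfaces as $\varepsilon\to0$. Our limit lies in $\{e=0\}$, where $\tilde f$ is a trigonometric polynomial.
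\end{remark}

\section{Perpetual stability of all solutions\label{sec:walls}}

Theorem \ref{th:dense} says nothing about the solutions which start close to $\{\Pi=0\}$. We now confine these as well. In section \ref{sec:method} we reduce the problem to finding a finite system of polynomials with two properties. In section \ref{sec:verif} we construct such systems, and in section \ref{sec:time} we draw the conclusions.

\subsection{The method\label{sec:method}}

Let $X$ stand for either $\Db$ or $\Omega$, and let $h$ be real and holomorphic in a complex neighborhood of $X$. Let $\K=-\K$ be a finite subset of $\Z^n\setminus\{0\}$. For a function $F(p,E)$ of the actions and the energy we write $F^h(p)=F(p,h(p))$.

\begin{definition}
A wall is a pair $(L,F)$, where $L\subset\R^n$ is a linear subspace and $F(p,E)$ is a real polynomial with $F(p+v,E)=F(p,E)$ for all $v\in L$. Given a finite system of walls $(L_j,F_j)$, we put
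\begin{equation*}
G_k=\prod_{j\,:\,k\notin L_j}F_j\qquad\text{for }k\in\Z^n.
\end{equation*}
\begin{enumerate}
\item The system is $\K$-nonresonant on $X$ if for every $k\in\K$ there are real functions $a_k,b_k$, holomorphic near $X$, such that
\begin{equation}
a_k\,G_k^h+b_k\;k\cdot\omega=1. \label{eq:bezout}
\end{equation}
\item The system is $\delta$-fine if on every continuum in $\Db$ which has diameter at least $\delta$ and lies in a level set of $h$, some $F_j^h$ takes both positive and negative values.
\end{enumerate}
\end{definition}

Note that $G_0=1$ and $G_{-k}=G_k$. We can therefore assume that $a_{-k}=a_k$ and $b_{-k}=-b_k$.

\begin{theorem}
\label{th:walls} Let $f_1,\dots,f_m$ be polynomial perturbations of degree at most $N$, and let $\K=\{k:0<|k|\leq mN\}$. Assume that there is a $\delta$-fine system of walls which is $\K$-nonresonant on $X$. Then there is a real function $H_\varepsilon(p,\theta)$, holomorphic in $(p,\theta,\varepsilon)$ near $X\times\T^n_\sigma\times\{0\}$, such that
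\begin{equation}
H_\varepsilon=h+\varepsilon f_1+\dots+\varepsilon^mf_m+O(\varepsilon^{m+1}), \label{eq:jet}
\end{equation}
and $\tau(H_\varepsilon,\delta)=\infty$ for all sufficiently small real $\varepsilon$.
\end{theorem}

\begin{proof}
We first describe a class of Hamiltonians for which the walls are invariant. For $\nu=1,\dots,m$ consider real functions
\begin{align*}
Z_\nu(p,\theta,E)&=\sum_{|k|\leq\nu N}Z_{\nu,k}(p)\,G_k(p,E)\exp(ik\cdot\theta),\\
S_\nu(p,\theta)&=\sum_{0<|k|\leq\nu N}S_{\nu,k}(p)\exp(ik\cdot\theta),
\end{align*}
whose coefficients, holomorphic near $X$, will be chosen below. Put $Z=\sum\varepsilon^\nu Z_\nu$. By the implicit function theorem, the equation
\begin{equation}
K_\varepsilon=h(p)+Z(p,\theta,K_\varepsilon) \label{eq:implicit}
\end{equation}
defines a real holomorphic function $K_\varepsilon(p,\theta)=h(p)+O(\varepsilon)$ near $X\times\T^n_\sigma\times\{0\}$.

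Let $u_j=F_j(p,K_\varepsilon)$. Since $K_\varepsilon$ is conserved by its own flow, differentiation of (\ref{eq:implicit}) gives
\begin{equation*}
\{u_j,K_\varepsilon\}=-\partial_pF_j\cdot\partial_\theta K_\varepsilon
=\frac{-i}{1-\partial_EZ}\sum_{\nu,k}\varepsilon^\nu\,(k\cdot\partial_pF_j)\,Z_{\nu,k}\,G_k\exp(ik\cdot\theta),
\end{equation*}
where everything is evaluated at $E=K_\varepsilon$. If $k\in L_j$, then $k\cdot\partial_pF_j=0$. If $k\notin L_j$, then $G_k$ contains the factor $F_j$. Thus $\{u_j,K_\varepsilon\}$ is a multiple of $u_j$, and by (I2) the sign of $u_j$ is conserved.

Let $\Psi_\varepsilon$ be the time one map of the Hamiltonian $\sum\varepsilon^\nu S_\nu$. We define
\begin{equation*}
H_\varepsilon=K_\varepsilon\circ\Psi_\varepsilon.
\end{equation*}
The flow of $H_\varepsilon$ conserves the sign of each $u_j\circ\Psi_\varepsilon$, and $u_j\circ\Psi_\varepsilon=F_j^h+O(\varepsilon)$ uniformly on $\Db\times\T^n$.

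We now choose the coefficients so that (\ref{eq:jet}) holds. Expanding (\ref{eq:implicit}) and the Lie series of $\Psi_\varepsilon$, we find that the coefficient of $\varepsilon^\nu$ in $H_\varepsilon$ is
\begin{equation}
Z_\nu(p,\theta,h(p))-\omega\cdot\partial_\theta S_\nu+M_\nu. \label{eq:coef}
\end{equation}
Here $M_1=0$, and $M_\nu$ depends only on the $Z_\mu,S_\mu$ with $\mu<\nu$. It is a sum of products of derivatives of $h$ and of these functions, in which the indices $\mu$ add up to $\nu$. Hence $M_\nu$ has degree at most $\nu N$. Proceeding by induction, we write $f_\nu-M_\nu=\sum g_k(p)\exp(ik\cdot\theta)$ and set
\begin{equation*}
Z_{\nu,0}=g_0,\qquad Z_{\nu,k}=a_kg_k,\qquad S_{\nu,k}=i\,b_kg_k\qquad(k\neq0).
\end{equation*}
Then $Z_\nu$ and $S_\nu$ are real. By (\ref{eq:bezout}), the expression (\ref{eq:coef}) equals $f_\nu$.

It remains to prove the stability. Suppose that $\tau(H_\varepsilon,\delta)<\infty$ along a sequence $\varepsilon\to0$. The drifting solutions project onto continua in $\Db$ of diameter at least $\delta$. A subsequence of these converges, in the Hausdorff metric, to a continuum $\Gamma$ of diameter at least $\delta$. By conservation of energy $h$ is constant on $\Gamma$. By conservation of the signs, no $F_j^h$ takes both positive and negative values on $\Gamma$. This is impossible, since the system is $\delta$-fine.
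\end{proof}

\subsection{Verification of assumptions\label{sec:verif}}

We start with convex Hamiltonians, for which small closed walls are available.

\begin{lemma}
\label{lem:convex} Let $h$ be real analytic near $\Db$, with positive definite Hessian. For any $\K$ and $\delta>0$ there is a $\delta$-fine system of walls which is $\K$-nonresonant on $\Db$.
\end{lemma}

\begin{proof}
Let $p_*\in\Db$. Let $L$ be spanned by those $k\in\K$ for which $k\cdot\omega(p_*)=0$, and let $\pi$ be the orthogonal projection onto $L^\perp$. For $r>0$ consider the wall given by $L$ and
\begin{equation*}
F(p,E)=|\pi(p-p_*)|^2+(E-h(p_*))^2-r.
\end{equation*}
By convexity, $p_*$ is the strict minimum of $h$ on $(p_*+L)\cap\Db$. Hence the set $\{p\in\Db:F^h(p)\leq0\}$ shrinks to $p_*$ as $r\to0$. We choose $r$ so that this set has diameter smaller than $\delta$, and so that $k\cdot\omega\neq0$ on it for all $k\in\K\setminus L$.

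Finitely many of the sets $\{F^h<0\}$ cover $\Db$. The corresponding walls form a $\delta$-fine system. For $k\in\K$ the functions $G_k^h$ and $k\cdot\omega$ have no common zero in $\Db$. So $\Delta=(G_k^h)^2+(k\cdot\omega)^2$ does not vanish near $\Db$, and (\ref{eq:bezout}) holds with $a_k=G_k^h/\Delta$ and $b_k=k\cdot\omega/\Delta$.
\end{proof}

In this lemma the complex domain of $a_k,b_k$ shrinks as $\K$ grows. To keep the domain fixed we need walls of a different kind.

Let $n=3$, and let $h$ be a real polynomial of degree $d\geq2$. Assume that its homogeneous part of degree $d$ does not vanish at any nonzero integer vector. Then for $k\in\Z^3\setminus\{0\}$ the polynomial $s\mapsto h(p+sk)-E$ has degree $d$ and a constant leading coefficient. Let $s_1,\dots,s_d$ be its complex roots. For an integer vector $l$ which is not parallel to $k$ we define the resultant
\begin{equation*}
R_{k,l}(p,E)=\prod_{\mu=1}^d l\cdot\omega(p+s_\mu k).
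\end{equation*}
Being symmetric in the roots, it is a real polynomial in $(p,E)$. It does not change when $p$ is translated along $k$. For $E=h(p)$ one root is zero. The others are the roots of $(h(p+sk)-h(p))/s$, which again has a constant leading coefficient. Therefore
\begin{equation}
l\cdot\omega\quad\text{divides the polynomial}\quad R_{k,l}^h. \label{eq:divides}
\end{equation}

\begin{definition}
\label{def:regular} A polynomial $h$ as above is regular if, for all nonparallel $k,l\in\Z^3$, the set
\begin{equation*}
B_{k,l}=\{p\in\R^3:k\cdot\omega(p)=0,\ R_{k,l}^h(p)=0\}
\end{equation*}
contains no continuum on which $h$ is constant.
\end{definition}

\begin{lemma}
\label{lem:regular} Every positive definite quadratic form on $\R^3$ is regular. For $n=3$ the regular polynomials are dense in $\A_0$.
\end{lemma}

\begin{proof}
The proof is given in Appendix \ref{app:regular}.
\end{proof}

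\begin{lemma}
\label{lem:three} Let $h$ be regular. For any $\K$ and $\delta>0$ there is a $\delta$-fine system of walls which is $\K$-nonresonant on $\Omega$.
\end{lemma}

\begin{proof}
We put
\begin{equation*}
R_0=\prod_{l\in\K}l\cdot\omega,\qquad R_k=\prod_{l\in\K\setminus\R k}R_{k,l}\quad\text{for }k\in\K.
\end{equation*}
We use only walls of the form
\begin{equation}
L=\R k,\qquad F(p,E)=1-q(p)R_k(p,E),\qquad k\in\K\cup\{0\}, \label{eq:special}
\end{equation}
where $q$ is a real affine function which is constant along $L$. If $l\in\K\setminus L$, then $l\cdot\omega$ divides $F^h-1$, by (\ref{eq:divides}) or by the definition of $R_0$. So for any finite system of such walls $l\cdot\omega$ divides $G_l^h-1$. This gives (\ref{eq:bezout}) with $a_l=1$ and a polynomial $b_l$.

Let $\Gamma\subset\Db$ be a continuum on which $h$ is constant. We claim that $R_k^h(p)\neq0$ for some $p\in\Gamma$ and some $k\in\K\cup\{0\}$. Otherwise every $p\in\Gamma$ satisfies $k\cdot\omega(p)=0$ for some $k\in\K$, and also $R_{k,l}^h(p)=0$ for this $k$ and some $l$. Then $\Gamma$ is covered by finitely many closed sets $B_{k,l}$. One of them contains a nonempty relatively open subset of $\Gamma$, and hence a subcontinuum of $\Gamma$. This contradicts regularity and proves the claim.

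Take such $p$ and $k$. The set $\Gamma$ is not contained in $p+\R k$, because for $k\neq0$ the polynomial $h$ is not constant on this line. Let $p'\in\Gamma\setminus(p+\R k)$. We can choose $q$ in (\ref{eq:special}) with $q(p')=0$ and $q(p)R_k^h(p)=2$. Then $F^h(p)=-1$ and $F^h(p')=1$.

The same $F^h$ changes sign on all continua close to $\Gamma$. The continua in $\Db$ which have diameter at least $\delta$ and lie in level sets of $h$ form a compact set in the Hausdorff metric. So finitely many walls (\ref{eq:special}) form a $\delta$-fine system.
\end{proof}

\subsection{Stability and the diffusion time\label{sec:time}}

Theorem \ref{th:walls}, together with Lemmas \ref{lem:convex} and \ref{lem:three}, gives the following result.

\begin{theorem}
\label{th:stable} Assume that one of the following holds.
\begin{enumerate}
\item The dimension $n$ is arbitrary, $h$ is real analytic near $\Db$ with positive definite Hessian, and $X=\Db$.
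\item The dimension is $n=3$, $h$ is a regular polynomial, and $X=\Omega$.
\end{enumerate}
Then for any polynomial perturbations $f_1,\dots,f_m$ and any $\delta>0$ there is a real family
\begin{equation*}
H_\varepsilon=h+\varepsilon f_1+\dots+\varepsilon^mf_m+O(\varepsilon^{m+1}),
\end{equation*}
holomorphic near $X\times\T^n_\sigma\times\{0\}$, with $\tau(H_\varepsilon,\delta)=\infty$ for all small $\varepsilon$.
\end{theorem}

So no finite part of such an expansion, however nondegenerate, forces a drift of a given size. We now obtain our main result on the time.

\begin{theorem}
\label{th:time} Let $n=3$, and let $T:(0,1)\to(0,\infty)$ be any function.
\begin{enumerate}
\item The $T$-slow pairs $(h,f)$ form a residual subset of $\A_0\times\A$.
\item For every regular $h$, in particular for $h=\frac12|p|^2$, the pair $(h,f)$ is $T$-slow for a residual set of $f\in\A$.
\end{enumerate}
\end{theorem}

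\begin{proof}
Let $h$ be regular, let $f$ be a polynomial perturbation, and let $\delta>0$. We apply the second case of Theorem \ref{th:stable} with $m=1$ and $f_1=f$. For small $\varepsilon>0$ the function $f^\varepsilon=(H_\varepsilon-h)/\varepsilon$ belongs to $\A$ and satisfies
\begin{equation}
\Vert f^\varepsilon-f\Vert=O(\varepsilon),\qquad\tau(h+\varepsilon f^\varepsilon,\delta)=\infty. \label{eq:feps}
\end{equation}
Polynomial perturbations are dense in $\A$, and by Lemma \ref{lem:regular} regular polynomials are dense in $\A_0$. Both claims now follow from Lemma \ref{lem:baire}, applied to $\A_0\times\A$ and to $\{h\}\times\A$.
\end{proof}

\begin{remark}
Take, for instance, $T(\varepsilon)=\exp\exp(1/\varepsilon)$. For a generic pair there are then no constants $\delta,C,a>0$, even depending on the pair, such that $\tau(h+\varepsilon f,\delta)\leq\exp(C\varepsilon^{-a})$ for all small $\varepsilon>0$.
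\end{remark}

\begin{remark}
By (\ref{eq:feps}), for $n=3$ and any $\delta>0$, the pairs which drift by $\delta$ for all small $\varepsilon>0$ have empty interior in $\A_0\times\A$. A criterion which consists of finitely many strict inequalities between continuous functionals of $(h,f)$ holds on an open set. So no such criterion can validate a drift of size $\delta$ over a range $0<\varepsilon\leq\varepsilon_0$. A proof for a concrete a priori stable system has to use more than norm enclosures of the Hamiltonian on a fixed complex domain.
\end{remark}

\section{Smooth perturbations\label{sec:smooth}}

In this section $n$ is arbitrary and $h$ is $C^\infty$ near $\Db$. We assume the following.
\begin{itemize}
\item[(S)] For every nonzero subspace $L$ spanned by integer vectors, and every $p\in\Db$, the critical points of $h|_{p+L}$ which lie in $\Db$ form a totally disconnected set.
\end{itemize}
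This holds for strictly convex $h$. It also holds for the steep functions of \cite{N}, since steepness provides arbitrarily small spheres without critical points around each critical point of $h|_{p+L}$. Some such condition is needed: for certain $h$ which violate it, fast diffusion takes place for an open and dense set of perturbations \cite{BK}.

Given a finite set $\K=-\K\subset\Z^n\setminus\{0\}$, we call $F\in C^\infty(\R^n)$ \emph{adapted} if, for every $k\in\K$, we have $k\cdot\nabla F=0$ in a neighborhood of
\begin{equation*}
\Sigma_k=\{p\in\Db:k\cdot\omega(p)=0\}.
\end{equation*}

\begin{lemma}
\label{lem:adapted} If (S) holds, then adapted functions are dense in $C^0(\Db)$.
\end{lemma}

\begin{proof}
The proof is given in Appendix \ref{app:adapted}.
\end{proof}

\begin{theorem}
\label{th:smooth} Assume (S), and let $2\leq r\leq\infty$.
\begin{enumerate}
\item For any function $T$, the pair $(h,f)$ is $T$-slow for a residual set of $f\in C^r(\Db\times\T^n)$.
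\item Let $B_1,B_2\subset\Db$ be disjoint compact sets. For a dense set of $f\in C^r(\Db\times\T^n)$ there is an $\varepsilon_0>0$ such that, for all $|\varepsilon|<\varepsilon_0$, no solution of $h+\varepsilon f$ passes within $\Db\times\T^n$ from $B_1\times\T^n$ to $B_2\times\T^n$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $f$ be a polynomial perturbation with nonzero harmonics in $\K$. Suppose that we are given finitely many adapted functions. We choose real smooth functions $\chi_k=\chi_{-k}$, equal to one near $\Sigma_k$, and supported where $k\cdot\nabla F=0$ for each of the given $F$. The functions
\begin{equation*}
Z=f_0+\sum_{k\in\K}\chi_kf_k\exp(ik\cdot\theta),\qquad
S=\sum_{k\in\K}\frac{i(1-\chi_k)f_k}{k\cdot\omega}\exp(ik\cdot\theta)
\end{equation*}
are real and smooth near $\Db\times\T^n$. They satisfy $Z+\{h,S\}=f$, and each given $F$ is a first integral of $h+\varepsilon Z$. Let $\Psi_\varepsilon$ be the time $\varepsilon$ map of $S$. Then $F\circ\Psi_\varepsilon$ is a first integral of
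\begin{equation*}
H_\varepsilon=(h+\varepsilon Z)\circ\Psi_\varepsilon=h+\varepsilon f+\varepsilon^2R_\varepsilon.
\end{equation*}
Here $R_\varepsilon(z)$ is smooth in $(\varepsilon,z)$, for small $|\varepsilon|$ and for $z=(p,\theta)$ near $\Db\times\T^n$.

To prove the first claim, let $\delta>0$. By Lemma \ref{lem:adapted} there are adapted $F_1,\dots,F_n$ with $|(F_1,\dots,F_n)(p)-p|<\delta/3$ on $\Db$. For small $\varepsilon$ the conserved vector $(F_1,\dots,F_n)\circ\Psi_\varepsilon$ differs from $p$ by less than $\delta/2$. Hence $\tau(H_\varepsilon,\delta)=\infty$. Since $f+\varepsilon R_\varepsilon\to f$ in $C^\infty$, Lemma \ref{lem:baire} applies.

To prove the second claim, we take one adapted $F$ with $F<-1$ on $B_1$ and $F>1$ on $B_2$. For small $\eta>0$ let
\begin{equation*}
u_\varepsilon=\eta\,F\circ\Psi_\varepsilon-\varepsilon.
\end{equation*}
This is a first integral of $H_\varepsilon$, and $\partial_\varepsilon u_\varepsilon<-1/2$. By the implicit function theorem, the equation $u_\varepsilon(z)=0$ has a unique solution $\varepsilon=e(z)$, and $e\to0$ in $C^\infty$ as $\eta\to0$. So the function
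\begin{equation*}
\tilde f(z)=f(z)+e(z)R_{e(z)}(z)
\end{equation*}
tends to $f$ in $C^\infty$ as $\eta\to0$. We have
\begin{equation*}
h+\varepsilon\tilde f-H_\varepsilon=\varepsilon\left(eR_e-\varepsilon R_\varepsilon\right).
\end{equation*}
Both the right hand side and $u_\varepsilon$ are smooth multiples of $e-\varepsilon$, and for $u_\varepsilon$ the factor does not vanish. Hence $h+\varepsilon\tilde f=H_\varepsilon+u_\varepsilon w_\varepsilon$ with a smooth $w_\varepsilon$, and
\begin{equation*}
\{u_\varepsilon,h+\varepsilon\tilde f\}=u_\varepsilon\{u_\varepsilon,w_\varepsilon\}.
\end{equation*}
By (I2), the flow of $h+\varepsilon\tilde f$ conserves the sign of $u_\varepsilon$. For fixed $\eta$ and all small $|\varepsilon|$, this sign is negative on $B_1\times\T^n$ and positive on $B_2\times\T^n$.
\end{proof}

\begin{remark}
In the theorems of Mather type, the perturbations which realize a given passage are generic in an open set which contains the initial segments $\{\varepsilon f:0<\varepsilon<\varepsilon_0(f)\}$ of most rays. By the second claim, the exceptional perturbations fill such a segment for a dense set of rays.
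\end{remark}

\section{Example of application\label{sec:example}}

For quadratic $h$ the construction of section \ref{sec:dense} can be checked by hand. Consider
\begin{equation*}
h=\tfrac12|p|^2,\qquad f=\cos\theta_1+\cos\theta_2+\cos\theta_3+\cos(\theta_1+\theta_2+\theta_3).
\end{equation*}
Let $k_1,\dots,k_4$ be the four harmonics which appear in $f$. We put
\begin{equation*}
\Pi(P)=P_1P_2P_3(P_1+P_2+P_3),\qquad
v(P,\theta)=\sum_{j=1}^4\frac{\Pi(P)}{k_j\cdot P}\cos(k_j\cdot\theta)\,k_j.
\end{equation*}
The vector $v$ is a polynomial in $P$ and a gradient in $\theta$, and $P\cdot v=\Pi f$. We treat only $\varepsilon>0$, so we can take $e=\eta\,\Pi^2$. For small $\eta>0$ we define $\tilde f\in\A$ by
\begin{equation*}
p=P-\eta\,\Pi(P)\,v(P,\theta),\qquad\tilde f(p,\theta)=f(\theta)-\frac\eta2\,|v(P,\theta)|^2.
\end{equation*}
Then $\Vert\tilde f-f\Vert=O(\eta)$. Expanding the square, we find that
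\begin{equation*}
\tfrac12|p|^2+\eta\,\Pi(P)^2\,\tilde f(p,\theta)=\tfrac12|P|^2.
\end{equation*}
So for every $\varepsilon>0$ the set $\{\Pi(P)^2=\varepsilon/\eta\}$ consists of invariant tori of $\frac12|p|^2+\varepsilon\tilde f$, with no arithmetic condition on $P$. A solution which starts with $|\Pi(p)|>2\sqrt{\varepsilon/\eta}$ can never reach, within $\Db$, any of the four resonant planes $k_j\cdot p=0$.

\section{Appendix}

\subsection{Proof of Lemma \protect\ref{lem:regular}\label{app:regular}}

\begin{proof}
Let $h$ be a positive definite quadratic form. If $k\cdot\omega(p)=0$, then $h(p+sk)=h(p)+s^2h(k)$, so $R^h_{k,l}(p)=(l\cdot\omega(p))^2$. Thus $B_{k,l}$ is a line through the origin, and it meets each level set of $h$ in at most two points.

Polynomials are dense in $\A_0$. For the second claim it is therefore enough to show that, for each $d\geq7$, the regular polynomials are dense among the real polynomials of degree at most $d$. Let $\mathcal P$ be the space of complex polynomials of degree at most $d$ in three variables. Since $d\geq7$, the values and the gradients of an element of $\mathcal P$ can be prescribed arbitrarily at up to four distinct points of $\C^3$.

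Fix nonparallel $k,l\in\Z^3$, a nonzero linear form $\lambda$ with rational coefficients and $\lambda(k)=0$, and rational numbers $r_1\neq r_2$. Consider configurations $(p_1,s_1,p_2,s_2)\in(\C^3\times\C)^2$ with $\lambda(p_j)=r_j$, and the equations
\begin{equation}
\begin{gathered}
k\cdot\omega(p_j)=0,\qquad l\cdot\omega(p_j+s_jk)=0,\qquad h(p_j+s_jk)=h(p_j)\qquad(j=1,2),\\
h(p_1)=h(p_2).
\end{gathered} \label{eq:system}
\end{equation}
We distinguish four cases, according to which of the $s_j$ vanish. Let $\nu$ be the number of nonzero $s_j$. In each case the configurations form an algebraic manifold of dimension $4+\nu$. The points $p_1,p_2$ and the points $p_j+s_jk$ with $s_j\neq0$ are $2+\nu$ distinct points. So for a fixed configuration (\ref{eq:system}) imposes $5+\nu$ independent linear conditions on $h\in\mathcal P$. (For $s_j=0$ we use here that $k$ and $l$ are independent.) The pairs of a configuration and a polynomial which satisfy (\ref{eq:system}) thus form an algebraic manifold of dimension $\dim\mathcal P-1$. Hence the polynomials for which (\ref{eq:system}) is solvable lie in a proper algebraic subset of $\mathcal P$. The real points of this subset are nowhere dense among the real polynomials.

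There are countably many choices of $k,l,\lambda,r_1,r_2$. By the Baire theorem, for a dense set of real $h$ none of the systems (\ref{eq:system}) is solvable, and the homogeneous part of degree $d$ vanishes at no nonzero integer vector. We show that such an $h$ is regular. Suppose that $h$ is constant on a continuum $\Gamma\subset B_{k,l}$. Then $\Gamma$ does not lie in a line parallel to $k$. So some form $\lambda$ as above is not constant on $\Gamma$, and takes two distinct rational values at points $p_1,p_2\in\Gamma$. By the definition of $B_{k,l}$, there are $s_1,s_2\in\C$ for which (\ref{eq:system}) holds. This is a contradiction.
\end{proof}

\subsection{Proof of Lemma \protect\ref{lem:adapted}\label{app:adapted}}

\begin{proof}
Let $L\neq0$ be a subspace spanned by vectors from $\K$. Put $\Sigma_L=\{p\in\Db:\omega(p)\perp L\}$. Let $\mathcal B_L$ be the algebra of smooth functions, defined near $\Sigma_L$, whose derivatives along $L$ vanish.

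We first show that $\mathcal B_L$ separates any two points $p\neq p'$ of $\Sigma_L$. Let $\pi$ be the orthogonal projection onto $L^\perp$. If $\pi p\neq\pi p'$, then a linear function separates them. Otherwise both points lie in the compact set $\Sigma_L\cap(p+L)$, which is totally disconnected by (S). So there is an open $U\subset\R^n$, whose boundary misses this set, with $p\in U$ and $p'\notin\overline U$. The compact set $\pi(\Sigma_L\cap\partial U)$ does not contain $\pi p$. Take a smooth $\beta$ which vanishes near this set and has $\beta(\pi p)=1$. The function equal to $\beta\circ\pi$ in $U$ and to zero outside of $U$ belongs to $\mathcal B_L$, and separates $p$ from $p'$. By the Stone--Weierstrass theorem, $\mathcal B_L$ is dense in $C^0(\Sigma_L)$.

For $p\in\Db$ let $L(p)$ be spanned by the $k\in\K$ with $k\cdot\omega(p)=0$. We have $L(p')\subset L(p)$ for $p'$ close to $p$. Hence the sets $Y_j=\{p\in\Db:\dim L(p)\geq j\}$ are compact. Say that $F$ is adapted at $p$ if its derivatives along $L(p)$ vanish near $p$. The set of such points is open in $\Db$, and a function which is adapted at all points of $Y_1$ is adapted. Since $Y_{n+1}$ is empty, it suffices to prove the following for $j=n,\dots,1$: a smooth $F$ which is adapted on $Y_{j+1}$ can be uniformly approximated by smooth functions adapted on $Y_j$.

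The set $Y_j$ is the union of the finitely many $\Sigma_L$ with $\dim L=j$. Two of these can meet only inside $Y_{j+1}$, and $L(p)=L$ on $\Sigma_L\setminus Y_{j+1}$. We correct $F$ near each of them in turn.

Fix such an $L$. Let $N$ be the compact set of those points of $\Sigma_L$ at which $F$ is not adapted. It is disjoint from $Y_{j+1}$. Choose $\varphi\in\mathcal B_L$ uniformly close to $F$ on $\Sigma_L$. Choose also $\chi\in\mathcal B_L$ with values in $[0,1]$, equal to one near $N$ and to zero near $\Sigma_L\cap Y_{j+1}$. (Compose an approximation of an Urysohn function with a smooth step function.) The compact set $N'=\Sigma_L\cap\mathrm{supp}\,\chi$ misses $Y_{j+1}$ and all the other sets $\Sigma_{L'}$ with $\dim L'=j$. Let $\psi$ be a cutoff function which equals one near $N'$ and is supported in a small neighborhood of $N'$ that also misses these sets. We put
\begin{equation*}
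\tilde F=F+\psi\chi\,(\varphi-F).
\end{equation*}
Then $\tilde F$ is uniformly close to $F$. It coincides with $F$ near $Y_{j+1}$ and near the other $\Sigma_{L'}$. Near $\Sigma_L$ we have $\tilde F=\chi\varphi+(1-\chi)F$, which equals $\varphi$ near $N$. Near any point of $\Sigma_L\setminus(N\cup Y_{j+1})$, the derivatives of $\chi$, $\varphi$ and $F$ along $L$ all vanish. So $\tilde F$ is adapted at every point of $\Sigma_L$, as required.
\end{proof}

\end{document}
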